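\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
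\newtheorem*{remark}{Remark}

\begin{document}

\title{Flat Commutative Algebras over the Sphere Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Let $S$ denote the sphere spectrum. The polynomial ring $\Z[t]$ has two familiar counterparts among $E_\infty$-rings. One is the free $E_\infty$-ring $\bigoplus_n \Sigma^\infty_+ B\Sigma_n$, which has a good universal property but carries the homology of all the symmetric groups. The other is the monoid algebra $S[t] = \Sigma^\infty_+ \Z_{\geq 0}$, which has the right homology but is hard to map out of. The second is \emph{flat} over $S$ in the sense of Lurie \cite[\S 4.2]{DAG3}. Here an $E_\infty$-ring $R$ is flat over $S$ if the ring $A = \pi_0 R$ is torsion free and $\pi_* R \simeq \pi_* S \otimes A$. We then call $R$ a \emph{lift} of $A$. A lift of $A$ provides a flat $E$-algebra $E \otimes R$ for every $E_\infty$-ring $E$, so it is a model for the affine scheme $\operatorname{Spec} A$ over all multiplicative cohomology theories at once. To see how much of ordinary commutative algebra survives in the theory of $E_\infty$-rings, one would like to know which rings have lifts, and how many.

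Monoid algebras have lifts, and an \'etale algebra over a ring with a lift has one as well \cite[\S 7.5]{HA}. After $p$-completion, the Witt vectors of a perfect $\F_p$-algebra have a unique lift \cite[\S 5.2]{Ell2}. On the other hand, $\Z[i]$ has no lift \cite{SVW}. There is a general reason for this: the power operations on a lift of $A$ equip each completion $A^\wedge_p$ with a ring endomorphism $\varphi$ satisfying $\varphi(a) \equiv a^p$ modulo $p$. In other words, $A^\wedge_p$ becomes a \emph{$\delta$-ring}, with $\delta(a) = (\varphi(a) - a^p)/p$.

A Frobenius lift is a single operation on $\pi_0$, while an $E_\infty$-structure consists of infinitely many coherent homotopies. We will show that, for a large class of rings, the former is nevertheless enough to construct the latter, and at odd primes to determine it.

\begin{maintheorem}\label{A}
Let $A$ be a $p$-complete, $p$-torsion free $\delta$-ring. Suppose that the cotangent complex of $A/p$ over $\F_p$ has projective amplitude $\leq e$, where $e \geq 0$.
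\begin{itemize}
\item[$(1)$] If $e \leq 2p-4$, there is a flat $p$-complete $E_\infty$-ring $R$ with $\pi_0 R \simeq A$ as $\delta$-rings.
\item[$(2)$] If $e \leq 2p-5$, then $R$ is unique up to equivalence. Moreover, for every flat $p$-complete $E_\infty$-ring $R'$, the map
$$ \Map(R, R') \rightarrow \Hom_\delta(A, \pi_0 R') $$
is $(2p-5-e)$-connective.
\end{itemize}
\end{maintheorem}

We can take $e=0$ if $A/p$ is smooth over a perfect field, and $e=1$ if it is a local complete intersection of finite type. Assembling the primes, we obtain the following:

\begin{maintheorem}\label{B}
\begin{itemize}
\item[$(1)$] Every smooth $\Z$-algebra $A$ has a lift to the sphere spectrum. The Frobenius lifts which it induces on the completions $A^\wedge_p$ can be prescribed arbitrarily.
\item[$(2)$] The homotopy category of flat $E_\infty$-rings with $\pi_0$ smooth over $\Z[\frac{1}{2}]$ is equivalent to the category of smooth $\Z[\frac{1}{2}]$-algebras equipped with a Frobenius lift on each $p$-adic completion.
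\item[$(3)$] A flat local complete intersection of finite type over $\Z[\frac{1}{2}]$ has a lift if and only if each of its $p$-adic completions has a Frobenius lift.
\end{itemize}
\end{maintheorem}

The main step is to find an object which has the virtues of both of the counterparts of $\Z[t]$ mentioned above. We will construct a flat $p$-complete $E_\infty$-ring $S\langle x \rangle$, whose $\pi_0$ is the free $\delta$-ring on one generator, which is free in a range of degrees \emph{when tested against other flat $E_\infty$-rings} (Theorem \ref{free}). It is a filtered deformation of a monoid algebra on infinitely many variables. The cells of such a monoid algebra are the successive quotients of the symmetric powers of the sphere spectrum. The obstructions to deforming it, and to mapping out of the result, therefore lie in the stable cohomotopy of these quotients. The Segal conjecture for elementary abelian groups makes them vanish.

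In \S\ref{sec1} we describe the Frobenius of a flat $E_\infty$-ring and prove the cohomotopy estimates. In \S\ref{sec2} we construct $S\langle x \rangle$. In \S\ref{sec3} we prove Theorems \ref{A} and \ref{B} by resolving a $\delta$-ring by free ones, and give a version for schemes which are not affine.

\begin{remark}
The Frobenius used here is a case of the Tate-valued Frobenius of Nikolaus and Scholze \cite{NS}; see also \cite{Ni, Yu}. For perfect $A/p$, the cotangent complex vanishes and lifts are rigid \cite{Ell2, BSY, An}. Beyond that case, the closest work we know is that of Carmeli \cite{Ca} and of Carmeli, Nikolaus and Yuan \cite{CNY}, who compute spaces of maps out of spherical group rings and compare them with $\delta$-ring data. Our method of lifting attaching maps from an associated graded algebra is the one used by Burklund for Moore spectra \cite[\S 2]{Bu}; compare \cite{GKR}. To our knowledge, the existence of lifts with arbitrarily prescribed Frobenius is new, as is the lift of the free $\delta$-ring.
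\end{remark}

\begin{remark}
At the prime $2$ we prove only existence, and only for $e=0$. At odd primes, part $(2)$ of Theorem \ref{B} cannot be improved to an equivalence of $\infty$-categories (see Warning \ref{warn}). We do not decide whether every $p$-torsion free $\delta$-ring has a lift.
\end{remark}

\subsection*{Notation}

We fix a prime $p$. Except in the proof of Theorem \ref{B}, all spectra (including $S$) are $p$-complete, and so are all tensor products and colimits. We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $DX$ for $\map(X,S)$. We identify a pointed space with its suspension spectrum, and $\HH_*$ means homology with coefficients in $\F_p$.

For $n \geq 0$, a space is \emph{$n$-connective} if it is nonempty and its homotopy groups vanish in degrees $< n$. A map is $n$-connective if its homotopy fibers are. By the Milnor sequence, the composite of an infinite tower of $n$-connective maps is $n$-connective, and similarly for spectra.

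We refer to \cite[\S 2]{BS} for $\delta$-rings, which will always be $\Z_{(p)}$-algebras. The free $\delta$-ring $\Z_{(p)}\{X\}$ on a set $X$ is the polynomial ring on the elements $\delta^n(x)$, for $x \in X$ and $n \geq 0$. A connective complex $L$ of modules over a ring has \emph{projective amplitude $\leq e$} if $\Ext^i(L,M) = 0$ for all discrete $M$ and all $i > e$.

\section{Flat Spectra}\label{sec1}

In this section we study maps from classifying spaces into flat spectra. In \S\ref{flat} we reduce such questions to stable cohomotopy. The classifying space of $\Sigma_p$ gives rise to the Frobenius (\S\ref{frob}), and those of larger elementary abelian groups control the symmetric powers of the sphere (\S\ref{sym}).

\subsection{Basic Definitions}\label{flat}

\begin{definition}
A ($p$-complete) spectrum $M$ is \emph{flat} if it is connective and $\F_p \otimes M$ is discrete. An $E_\infty$-ring is \emph{flat} if its underlying spectrum is.
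\end{definition}

Flat spectra are closed under extensions, sums, tensor products and sequential colimits.

\begin{lemma}\label{retract}
Let $M$ be a flat spectrum.
\begin{itemize}
\item[$(1)$] The spectrum $M$ is a sum of copies of $S$. A map of flat spectra $M' \rightarrow M$ which is surjective on $\pi_0$ has a section, and its fiber is flat.
\item[$(2)$] The spectrum $M$ is a retract of a product of copies of $S$. In particular, if $DX$ is $c$-connective then so is $\map(X,M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift a basis of $\HH_0 M = (\pi_0 M)/p$ to $\pi_0 M$. The resulting map from a sum of spheres to $M$ is an isomorphism on homology, and so is an equivalence. This implies $(1)$.

Since the spectrum $\F_p$ has finite type, a product $\prod_I S$ is flat, with homology $\prod_I \F_p$. Choose an injection $\HH_0 M \rightarrow \prod_I \F_p$ and lift it to a map $M \rightarrow \prod_I S$. Its cofiber is flat, so the map is split by $(1)$.
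\end{proof}

\subsection{The Frobenius}\label{frob}

By the Segal conjecture for $C_p$, the ring $\pi_0 D(BC_{p+})$ is free over $\Z_p$ on $1$ and the transfer $[C_p]$ of $1$. Since $B\Sigma_p$ is the summand of $BC_p$ fixed by $\operatorname{Aut}(C_p)$, the group $\pi_0 DB\Sigma_p$ is free of rank one, on a class $\lambda$ which restricts to $p - [C_p]$. These descriptions pass to products and retracts. So for every flat $M$ we have
$$ [BC_{p+}, M] = \pi_0 M \oplus (\pi_0 M) [C_p], \qquad [B\Sigma_p, M] = (\pi_0 M) \lambda. $$

\begin{construction}
Let $R$ be an $E_\infty$-ring and $x \in \pi_0 R$. The $p$th extended power of $x$ is a map $B\Sigma_{p+} \rightarrow R$. We let $P(x): B\Sigma_p \rightarrow R$ be its restriction to the fiber of the collapse map $B\Sigma_{p+} \rightarrow S$. If $R$ is flat, we define $\delta(x) \in \pi_0 R$ by the equation $P(x) = \delta(x) \lambda$.
\end{construction}

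\begin{proposition}
If $R$ is a flat $E_\infty$-ring, then $\delta$ makes $\pi_0 R$ into a $\delta$-ring, functorially in $R$. In the monoid algebra $S[t]$ we have $\delta(t) = 0$.
\end{proposition}

\begin{proof}
On $BC_{p+}$, the extended power of $x$ is $x^p + \delta(x)(p - [C_p])$. Extended powers are multiplicative, and additive modulo transfers. Therefore $\varphi(x) = x^p + p\delta(x)$ is a ring homomorphism, and this suffices because $\pi_0 R$ is torsion free. The extended power of $t \in S[t]$ factors through the collapse map, so $P(t) = 0$.
\end{proof}

\subsection{Cohomotopy of Symmetric Powers}\label{sym}

\begin{notation}\label{Kn}
Let $\SP^n$ be the spectrum whose $j$th space is the $n$th symmetric power of $S^j$, and put $K_n = \SP^n / \SP^{n-1}$ for $n \geq 1$. We will use the following results of Nakaoka \cite{Na} and of Mitchell and Priddy \cite{MP}.
\begin{itemize}
\item[$(a)$] The spectrum $K_n$ vanishes unless $n$ is a power of $p$. The spectrum $L(k) = \Sigma^{-k} K_{p^k}$ has finite type and is $(2p^k - k - 2)$-connective. We have $L(0) = S$.
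\item[$(b)$] Let $M(k)$ be the Steinberg summand of $B(\Z/p)^k_+$. Then $M(k) \simeq L(k) \oplus L(k-1)$, where $L(-1) = 0$.
\end{itemize}
\end{notation}

The following consequence of the Segal conjecture is probably known to experts.

\begin{proposition}\label{segal}
Let $M$ be a flat spectrum. For $k \geq 1$, the spectrum $\map(K_{p^k}, M)$ is $c_k$-connective, where
$$ c_k = 2p^{k-1} - 2k - 1. $$
Moreover, $\map(\Z_p, M) = 0$.
\end{proposition}

Note that the sequence $c_k$ is nondecreasing, with $c_1 = -1$ and $c_2 = 2p-5$.

\begin{proof}
By Lemma \ref{retract}, we may assume that $M = S$. The last assertion is then a theorem of Lin \cite{Lin}.

Let $V = (\Z/p)^k$. By the theorem of Adams, Gunawardena and Miller \cite{AGM}, the tom Dieck splitting gives an equivalence
$$ D(BV_+) \simeq \bigoplus_{W \subseteq V} B(V/W)_+, $$
which commutes up to homotopy with the action of $\GL(V)$. In particular, the summands $DM(k)$ and $DL(k)$ are connective of finite type, so their connectivity can be read from their homology.

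The Steinberg module $\St_k$ is projective and self-dual, so that $\HH_* DM(k) \simeq \St_k \otimes_{\GL(V)} \HH_* D(BV_+)$. The subspaces of dimension $j$ contribute $\St_k \otimes_{G} \HH_* B(V/W)_+$, where $G$ is the stabilizer of one such subspace $W$. As a $G$-module, $\St_k$ is induced from the representation $\St_j \otimes \St_{k-j}$ of a Levi subgroup $\GL(W) \times \GL(V/W)$. The contribution is therefore
$$ (\St_j)_{\GL(W)} \otimes \HH_* M(k-j). $$
The first factor has dimension one for $j \leq 1$ and vanishes for $j \geq 2$. Thus $\HH_* DM(k) \simeq \HH_* M(k) \oplus \HH_* M(k-1)$. Using $(b)$ of Notation \ref{Kn} and induction on $k$, we find that $DL(k)$ has the same Poincar\'e series as $L(k) \oplus L(k-1)$. By $(a)$, it is $(2p^{k-1} - k - 1)$-connective. Now use $DK_{p^k} = \Sigma^{-k} DL(k)$.
\end{proof}

\section{The Free Flat Algebra}\label{sec2}

This section is devoted to the following result:

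\begin{theorem}\label{free}
There is a flat $E_\infty$-ring $S\langle x \rangle$ with the following properties:
\begin{itemize}
\item[$(1)$] The $\delta$-ring $\pi_0 S\langle x \rangle$ is the $p$-completion of $\Z_{(p)}\{x\}$.
\item[$(2)$] For every flat $E_\infty$-ring $R$, evaluation at $x$ is a $(2p-4)$-connective map $\Map(S\langle x \rangle, R) \rightarrow \pi_0 R$. In particular, it is surjective at every prime.
\end{itemize}
\end{theorem}

In \S\ref{cells} we identify the cells of a monoid algebra. In \S\ref{line} we deform $S[y]$ to an auxiliary algebra $T$ whose indecomposables are known. In \S\ref{constr} we build $S\langle x \rangle$ together with a map to $T$, which allows us to identify its cells.

\subsection{Cell Structures}\label{cells}

Let $\Gamma$ be an abelian group. A \emph{filtered algebra} will mean a nonunital $E_\infty$-algebra $I$ in diagrams $F_0 I \rightarrow F_1 I \rightarrow \cdots$ of $\Gamma$-graded spectra (under Day convolution), with $F_0 I = 0$. We write $I(w)$ for the part of degree $w \in \Gamma$. The \emph{underlying ring} of $I$ is obtained by passing to the colimit, summing over $\Gamma$, and adjoining a unit. We write $Q(I)$ for the derived indecomposables of $I$, that is, its topological Andr\'e--Quillen homology. The functors $Q$ and $\gr$ preserve colimits and commute with one another.

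\begin{construction}\label{skel}
Given a map $a: \Sigma^{-1} K \rightarrow F_n I$, place $\Sigma^{-1} K$ in filtration $n$ and form the pushout $I'$ of the diagram of nonunital algebras $I \leftarrow \Sym^{\geq 1}(\Sigma^{-1} K) \rightarrow 0$. We say that $I'$ is obtained by \emph{attaching the cell $K$ in filtration $n$}. Since $F_0 I = 0$, this leaves $F_m I$ unchanged for $m < n$, and replaces $F_n I$ by the cofiber of $a$. There is a cofiber sequence $Q(I) \rightarrow Q(I') \rightarrow K$.

It follows that every filtered algebra $I$ is the colimit of its \emph{skeleta} $0 = I^{(0)} \rightarrow I^{(1)} \rightarrow \cdots$. Here $I^{(n)}$ is obtained from $I^{(n-1)}$ by attaching the cofiber of $F_n I^{(n-1)} \rightarrow F_n I$ in filtration $n$. This cell is $\gr_n Q(I)$, and we have $F_n I^{(n)} \simeq F_n I$. The same construction applies to algebras graded by the positive integers, and it commutes with $\gr$.
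\end{construction}

The next calculation is standard; compare \cite{BM, Ku}.

\begin{proposition}\label{monoid}
\begin{itemize}
\item[$(1)$] Let $U$ be the augmentation ideal of $S[y]$ at $y = 0$, graded by powers of $y$. Then the $n$th cell of $U$ is $K_n$.
\item[$(2)$] The indecomposables of the augmentation ideal of $S[t]$ at $t=1$ are $\Z_p$.
\end{itemize}
\end{proposition}

\begin{proof}
The indecomposables of an augmented algebra are the colimit over $j$ of the $j$-fold desuspension of the augmentation ideal of its $j$-fold bar construction \cite{BM}. The tensor of $S[t]$ with a simplicial set $X$ is $\bigoplus_n \SP^n(X)_+$, and $t$ acts by adding a base point. So the $j$-fold bar construction is $\bigoplus_n \SP^n(S^j)/\SP^{n-1}(S^j)$ in case $(1)$, and $\SP^\infty(S^j)_+ = K(\Z,j)_+$ in case $(2)$.
\end{proof}

In particular, $U^{(p-1)}$ is free on $y$. The next cell has $\Sigma^{-1} K_p \simeq B\Sigma_p$, and is attached along $P(y)$.

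\begin{definition}
Let $V$ be a set of variables, each with a degree in $\Gamma$. Let $U_V$ be the augmentation ideal of $S[V]$, graded by the length of monomials; it is a coproduct of copies of $U$. A \emph{deformation of $S[V]$} is a filtered algebra $I$ with an equivalence $\gr I \simeq U_V$.
\end{definition}

If $I$ is a deformation of $S[V]$, then $F_n I$ is flat, and $\pi_0 F_n I$ has a topological basis consisting of the monomials of lengths $1, \ldots, n$. The underlying ring of $I$ is flat, and its $\pi_0$ is the $p$-completion of $\Z[V]$.

\subsection{A Deformation of the Affine Line}\label{line}

\begin{proposition}\label{T}
Let $\Gamma = \Z/(p-1)$, and give $y$ degree $1$. There is a deformation $T$ of $S[y]$ such that $\delta(y) = y$ and the underlying spectrum of $Q(T)$ is $\Z_p$.
\end{proposition}

\begin{proof}
Suppose first that $p=2$. Filter $S[t]$ by the degree of polynomials, let $T$ be its augmentation ideal at $t=1$, and put $y = t-1$. Then $\delta(y) = (t^2 - 1 - (t-1)^2)/2 = y$, and Proposition \ref{monoid} computes $Q(T)$.

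Now let $p$ be odd. We construct skeleta $T^{(n)}$ with $\gr T^{(n)} \simeq U^{(n)}$. Let $T^{(p-1)}$ be free on $y$, and attach $K_p$ along
$$ P(y) - y\lambda: B\Sigma_p \rightarrow F_p T^{(p-1)}. $$
For $n > p$, we must lift the attaching map $\Sigma^{-1} K_n \rightarrow \gr_n T^{(n-1)}$ of $U^{(n)}$ to $F_n T^{(n-1)}$. The obstruction lies in $\pi_{-2} \map(K_n, F_{n-1} T^{(n-1)})$. Since $F_{n-1} T^{(n-1)}$ is flat, this group vanishes by Proposition \ref{segal}. In the colimit we obtain a deformation $T$ with $\delta(y) = y$.

Let $S[[t-1]]$ be the completion of $S[t]$ at $t-1$. Its augmentation ideal $\mathfrak{m}$ is a product of spheres, and hence flat. The Frobenius of $\Z_p[[t-1]]$ preserves the maximal ideal, so it is the substitution $t \mapsto t^p$. By the lemma of Lubin and Tate \cite{LT}, there is a power series $g = (t-1) + \cdots$ with $g(t^p) = g^p + pg$; that is, with $\delta(g) = g$.

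Forget the grading and the filtration, and map $T^{(p-1)}$ to $\mathfrak{m}$ by $y \mapsto g$. The obstruction to extending over $K_p$ is $(\delta(g) - g)\lambda = 0$. For $k \geq 2$, the obstruction to extending over $K_{p^k}$ lies in $\pi_{-1} \map(K_{p^k}, \mathfrak{m})$, which vanishes because $c_k \geq 2p-5 > 0$. So we obtain a map $T \rightarrow \mathfrak{m}$. On the homology of the underlying rings, we now have maps
$$ \F_p[y] \rightarrow \F_p[[t-1]] \leftarrow \F_p[t]. $$
Each of them exhibits the middle ring as a completion at the augmentation. They therefore induce equivalences on bar constructions, and hence on indecomposables. We conclude by Proposition \ref{monoid}.
\end{proof}

\subsection{The Construction}\label{constr}

Now let $\Gamma = \Z$, and let $V = \{x_0, x_1, \ldots\}$, where $x_i$ has degree $p^i$. We refer to this degree as \emph{weight}. Reducing weights modulo $p-1$, we have a fold map $U_V \rightarrow U$ which carries each $x_i$ to $y$.

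\begin{proposition}\label{J}
There is a deformation $J$ of $S[V]$, together with a map of $\Z/(p-1)$-graded filtered algebras $f: J \rightarrow T$ for which $\gr f$ is the fold map.
\end{proposition}

\begin{proof}
We construct maps $J^{(n)} \rightarrow T^{(n)}$ whose associated graded is the fold map $U_V^{(n)} \rightarrow U^{(n)}$. For $n=1$ both algebras are free, and we send $x_i$ to $y$. There is nothing to do unless $n = p^k$, so suppose that this is so and that $k \geq 1$. Write $J' = J^{(n-1)}$ and $T' = T^{(n-1)}$.

For each $i \geq 0$ we must attach a copy of $K_n$ of weight $w = p^{i+k}$. The attaching map of this cell in $U_V$, and the attaching map of the $n$th cell of $T$, are identified in $\gr_n T'(1)$. Together they give a map from $\Sigma^{-1} K_n$ to the target of
$$ \theta: F_n J'(w) \rightarrow \gr_n J'(w) \times_{\gr_n T'(1)} F_n T'(1). $$
It suffices to lift this map along $\theta$: attaching the cells then produces $J^{(n)}$, the map $J^{(n)} \rightarrow T^{(n)}$, and the required identification of associated graded objects.

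The fiber $G$ of $\theta$ is also the fiber of the map of flat spectra
$$ F_{n-1} J'(w) \rightarrow F_{n-1} T'(1). $$
We claim that this map is surjective on $\pi_0$. The target has a basis consisting of the powers $y^\ell$ with $1 \leq \ell < p^k$ and $\ell \equiv 1$ modulo $p-1$. Starting from $x_{i+k}$, repeatedly replace one variable $x_j$ with $j > i$ by $x_{j-1}^p$. This preserves the weight and increases the length by $p-1$, until we arrive at $x_i^{p^k}$. So there is a monomial of weight $w$ and of each length $\ell$ as above, and it maps to $y^\ell$. This proves the claim.

By Lemma \ref{retract}, the spectrum $G$ is flat. The obstruction to lifting along $\theta$ lies in $\pi_{-2} \map(K_n, G)$, which vanishes by Proposition \ref{segal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $S\langle x \rangle$ be the underlying ring of $J$, and put $x = x_0$. The map $P(x_i)$ factors through $F_p J(p^{i+1})$, whose $\pi_0$ has basis $x_{i+1}$ and $x_i^p$. Thus $\delta(x_i) = a x_{i+1} + b x_i^p$ for some $a,b \in \Z_p$. Applying $f$ gives $y = ay + by^p$, so that $\delta(x_i) = x_{i+1}$. This proves $(1)$.

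The weight $w$ part of $Q(J)$ vanishes unless $w = p^m$ for some $m \geq 0$. Put $C_m = Q(J)(p^m)$. This is a filtered spectrum whose nonzero graded pieces are $\gr_{p^k} C_m = K_{p^k}$ for $0 \leq k \leq m$; the $k$th of these comes from the variable $x_{m-k}$. The map $f$ carries each of them by an equivalence to the corresponding graded piece of $Q(T)$. So we have a cofiber sequence
$$ C_m \rightarrow \Z_p \rightarrow Z_m, $$
where $Z_m$ has an exhaustive filtration with graded pieces $K_{p^k}$ for $k > m$. Let $R$ be flat. By Proposition \ref{segal}, the spectrum $\map(Z_m,R)$ is $c_{m+1}$-connective and $\map(\Z_p, R) = 0$. Therefore $\map(C_m, R) \simeq \Sigma \map(Z_m,R)$ is $(c_{m+1}+1)$-connective. For $m \geq 1$, it is in particular $(2p-4)$-connective.

Now forget the filtration on $J$, and apply Construction \ref{skel} to the grading by weight. This expresses $S\langle x \rangle$ as a colimit $R_0 \rightarrow R_1 \rightarrow \cdots$, where $R_0$ is the free $E_\infty$-ring on $x$ and $R_m$ is obtained from $R_{m-1}$ by attaching the cell $C_m$. We obtain fiber sequences
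$$ \Map(R_m, R) \rightarrow \Map(R_{m-1}, R) \rightarrow \Map(\Sigma^{-1} C_m, R). $$
The space on the right is $(2p-3)$-connective, so the map on the left is $(2p-4)$-connective. Finally, $\Map(R_0,R) = \Omega^\infty R \rightarrow \pi_0 R$ is $(2p-3)$-connective, because $R$ is a sum of spheres and $\pi_i S = 0$ for $0 < i < 2p-3$. Passing to the limit proves $(2)$.
\end{proof}

\section{Realization of $\delta$-Rings}\label{sec3}

For a set $X$, let $S\langle X \rangle$ be the tensor product of copies of $S\langle x \rangle$ indexed by $X$. It is flat, and by Theorem \ref{free} the map
$$ \Map(S\langle X \rangle, R) \rightarrow \Hom_\delta(\Z_{(p)}\{X\}, \pi_0 R) $$
is $(2p-4)$-connective for every flat $R$. This lets us lift diagrams of free $\delta$-rings, provided that their dimension is small. In \S\ref{pres} we show that the rings of Theorem \ref{A} are described by such diagrams. We prove Theorem \ref{A} in \S\ref{proofA} and deduce its consequences in \S\ref{apps}.

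\subsection{Presentations}\label{pres}

A simplicial $\delta$-ring $B$ is \emph{free} if it is obtained from $\Z_{(p)}$ by attaching cells along maps $\partial \Delta^n \rightarrow \Delta^n$. Each $B_n$ is then a free $\delta$-ring, on generators which are stable under the degeneracy maps. In this subsection, $L$ denotes the cotangent complex of simplicial commutative rings.

\begin{proposition}\label{present}
Let $A$ be a $p$-torsion free $\delta$-ring and put $A_0 = A/p$. Suppose that $L_{A_0/\F_p}$ has projective amplitude $\leq e$, and put $d = e+1$. Then there is a free simplicial $\delta$-ring $B$ with cells of dimension $\leq d$, and a map $B \rightarrow A$ which is surjective on $\pi_0$, such that $L_{A_0/(B/p)} = 0$.
\end{proposition}

\begin{proof}
Let $\Lambda = \bigoplus_{n \geq 0} A_0 h^n$ be the twisted polynomial ring in which $ha = a^p h$. On the differentials of a free $\delta$-ring $E = \Z_{(p)}\{X\}$, the map induced by $\varphi$ is uniquely divisible by $p$. The quotient $h$ satisfies $h(db) = b^{p-1} db + d\delta(b)$, and is natural in $E$. For any $\delta$-map $E \rightarrow A$, it makes $A_0 \otimes_E \Omega_E$ into a left $\Lambda$-module. Since $h^n(dx)$ is $d\delta^n(x)$ plus a combination of the $d\delta^j(x)$ with $j<n$, this module is free on the elements $dx$.

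For a free simplicial $\delta$-ring $B$ over $A$, let $C(B)$ be the normalized chain complex of $A_0 \otimes_B \Omega_B$. This is a complex of free $\Lambda$-modules with one generator for each cell, and it represents $A_0 \otimes L_{(B/p)/\F_p}$.

Choose a free resolution $B^\infty \rightarrow A$. As $A$ is torsion free, $C = C(B^\infty)$ represents $L_{A_0/\F_p}$. Let $F^*$ denote extension of scalars along the Frobenius of $A_0$. There is an exact sequence of complexes of $\Lambda$-modules
$$ 0 \rightarrow \Lambda \otimes_{A_0} F^* C \rightarrow \Lambda \otimes_{A_0} C \rightarrow C \rightarrow 0, $$
whose first map is $\mu \otimes c \mapsto \mu h \otimes c - \mu \otimes hc$. It shows that $C$ has projective amplitude $\leq d$ over $\Lambda$.

Let $B'$ be the $(d-1)$-skeleton of $B^\infty$. The complex $C/C(B')$ represents $L_{A_0/(B'/p)}$. It is $d$-connective and has projective amplitude $\leq d$ over $\Lambda$, so it is $N[d]$ for a projective $\Lambda$-module $N$. Adjoining a trivially attached $(d-1)$-cell to $B'$, mapping to zero in $A$, adds a copy of $\Lambda$ to $N$. By the Eilenberg swindle, we may therefore assume that $N$ is free.

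Let $I$ be the fiber of $B' \rightarrow A$, which is $(d-1)$-connective. By the Hurewicz theorem for the cotangent complex \cite[\S 25.3.6]{SAG}, we have $N \simeq A_0 \otimes_{\pi_0 B'} \pi_{d-1} I$. In particular $\pi_{d-1} I \rightarrow N$ is surjective. Choose elements of $\pi_{d-1} I$ which map to a $\Lambda$-basis of $N$, and form $B$ by attaching a $d$-cell to $B'$ along each. The map $B \rightarrow A$ lifts to $B^\infty$ relative to $B'$. The induced $\Lambda$-linear map $C(B)/C(B') \rightarrow C/C(B') \simeq N[d]$ takes a basis to a basis. Thus $C(B) \rightarrow C$ is a quasi-isomorphism, as required.
\end{proof}

\subsection{Proof of the Realization Theorem}\label{proofA}

We need two pieces of obstruction theory.

\begin{lemma}\label{diagram}
Let $\mathcal{C} \rightarrow \mathcal{D}$ be an essentially surjective functor from an $\infty$-category to an ordinary category, which induces $n$-connective maps on mapping spaces for some $n \geq 0$. Then every diagram in $\mathcal{D}$ indexed by a simplicial set of dimension $\leq n+1$ lifts to $\mathcal{C}$, up to isomorphism.
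\end{lemma}

\begin{proof}
Vertices and edges can be lifted by hypothesis. For $j \geq 2$, the obstruction to lifting a $j$-simplex with prescribed boundary is a map from $S^{j-2}$ to a fiber of one of the maps of mapping spaces. It is nullhomotopic if $j - 2 < n$.
\end{proof}

\begin{lemma}\label{etale}
Let $\widetilde{R}$ be a connective $E_\infty$-ring, and let $A_0$ be a connective $E_\infty$-algebra over $\F_p \otimes \widetilde{R}$ whose relative cotangent complex vanishes. Then there is a connective $\widetilde{R}$-algebra $R$ with $\F_p \otimes R \simeq A_0$, such that
$$ \Map_{\widetilde{R}}(R,R') \simeq \Map_{\F_p \otimes \widetilde{R}}(A_0, \F_p \otimes R') $$
for every connective $\widetilde{R}$-algebra $R'$.
\end{lemma}

\begin{proof}
This is the argument which constructs the spherical Witt vectors in \cite[\S 5.2]{Ell2}. Let $S' \rightarrow S''$ be a square-zero extension of connective $E_\infty$-rings by a connective module. By \cite[\S 7.4.2]{HA}, the obstructions to lifting a connective $(S'' \otimes \widetilde{R})$-algebra to $S' \otimes \widetilde{R}$, and to lifting maps out of it, are controlled by its relative cotangent complex. If that complex vanishes, the algebra lifts, the lift again has vanishing cotangent complex, and maps out of it lift uniquely. Apply this first along the tower $\{\Z/p^j\}$ and then along the Postnikov tower of $S$. We may pass to the limit in each case, since our algebras are $p$-complete and connective.
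\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $d = e+1 \leq 2p-3$, let $A_0 = A/p$, and choose $B \rightarrow A$ as in Proposition \ref{present}. We begin with two observations.

\begin{itemize}
\item[$(i)$] The $E_\infty$ cotangent complex of $A_0$ over $B/p$ vanishes. Indeed, the map $A_0 \rightarrow A_0 \otimes_{B/p} A_0$ is an isomorphism on $\pi_0$ and has vanishing algebraic cotangent complex. It is therefore an equivalence \cite[\S 25.3.6]{SAG}, so $A_0$ is an idempotent algebra over $B/p$.

\item[$(ii)$] Let $\mathfrak{a}$ be the kernel of $\pi_0 B \rightarrow A$, and let $A'$ be a $p$-complete ring. If $g: \pi_0 B \rightarrow A'$ kills $\mathfrak{a}$ modulo $p$, then it kills $\mathfrak{a}$. Indeed, the vanishing of $\pi_1 L_{A_0/(B/p)}$ gives $\mathfrak{a} = \mathfrak{a}^2 + p\mathfrak{a}$. So $g(\mathfrak{a}) \subseteq p^j A'$ implies $g(\mathfrak{a}) \subseteq p^{j+1} A'$ for every $j \geq 1$.
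\end{itemize}

Let $\mathcal{P}$ be the partially ordered set of nonempty subsets of $\{0, \ldots, d\}$; its nerve has dimension $d$. Restricting $B$ along the evident functor $\mathcal{P} \rightarrow \mathbf{\Delta}_{\leq d}$, we obtain a diagram $\sigma \mapsto \Z_{(p)}\{X_\sigma\}$ of free $\delta$-rings, indexed by $\mathcal{P}^{op}$. Since $B$ is free with cells of dimension $\leq d$, the simplicial $E_\infty$-algebra $B/p$ over $\F_p$ is a left Kan extension of its restriction to $\mathbf{\Delta}_{\leq d}^{op}$. By the cofinality statement of \cite[Lemma 1.2.4.17]{HA}, its geometric realization is the colimit of our diagram modulo $p$. Likewise, the colimit of our diagram in ordinary $\delta$-rings is $\pi_0 B$.

By Theorem \ref{free} and Lemma \ref{diagram} (with $n = 2p-4$), the $p$-completion of this diagram lifts to a diagram of $E_\infty$-rings $\sigma \mapsto S\langle X_\sigma \rangle$. Let $\widetilde{R}$ be its colimit, so that $\F_p \otimes \widetilde{R} \simeq B/p$. By $(i)$ and Lemma \ref{etale}, there is a connective $\widetilde{R}$-algebra $R$ with $\F_p \otimes R \simeq A_0$. In particular $R$ is flat. The maps $S\langle X_\sigma \rangle \rightarrow R$ induce a $\delta$-map $\pi_0 B \rightarrow \pi_0 R$, which reduces modulo $p$ to the given map to $A_0$. By $(ii)$, it factors through a $\delta$-map $A \rightarrow \pi_0 R$. This is an isomorphism modulo $p$ between $p$-complete torsion free rings, hence an isomorphism. This proves $(1)$.

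Now suppose that $d \leq 2p-4$, and let $R'$ be flat. The map
$$ \Map(\widetilde{R}, R') = \lim_{\sigma \in \mathcal{P}} \Map(S\langle X_\sigma \rangle, R') \rightarrow \Hom_\delta(\pi_0 B, \pi_0 R') $$
has fibers which are limits of $(2p-4)$-connective spaces over a simplicial set of dimension $d$. It is therefore $(2p-4-d)$-connective. Since $\F_p \otimes R'$ is discrete and $\pi_0 B \rightarrow A_0$ is surjective, Lemma \ref{etale} identifies $\Map(R,R')$ with the union of those components of $\Map(\widetilde{R},R')$ which kill $\mathfrak{a}$ modulo $p$. By $(ii)$, this is the inverse image of $\Hom_\delta(A, \pi_0 R')$. This proves the connectivity statement of $(2)$.

In particular, every $\delta$-isomorphism $A \simeq \pi_0 R'$ is induced by a map $R \rightarrow R'$. Such a map is an isomorphism on homology, and so is an equivalence.
\end{proof}

\subsection{Applications}\label{apps}

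\begin{proof}[Proof of Theorem \ref{B}]
In this proof, spectra are not assumed to be $p$-complete. Let $A$ be a torsion free ring. Suppose that for each $p$ we are given a flat $p$-complete $E_\infty$-ring $R_p$ with $\pi_0 R_p \simeq A^\wedge_p$. Form the fiber product
$$ R = A \times_{\prod_p A^\wedge_p} \prod_p R_p. $$
Then $\pi_0 R = A$. For $n > 0$ the group $\pi_n S$ is finite, so $\pi_n R = \prod_p \pi_n R_p \simeq \pi_n S \otimes A$. Thus $R$ is a lift of $A$, with completions $R_p$. The same calculation shows that every lift $R'$ of a ring $A'$ is recovered from its completions by this formula. Consequently
$$ \Map(R,R') \simeq \Hom(A,A') \times_{\prod_p \Hom(A^\wedge_p, A'^\wedge_p)} \prod_p \Map(R^\wedge_p, R'^\wedge_p). $$

If $A$ is smooth over $\Z$, each $A^\wedge_p$ admits a Frobenius lift, by formal smoothness. Assertion $(1)$ then follows from Theorem \ref{A} with $e=0$. For odd $p$ we have $2p-5 \geq 1$, so $\pi_0 \Map(R^\wedge_p, R'^\wedge_p) = \Hom_\delta(A^\wedge_p, A'^\wedge_p)$. Together with the displayed formula, this proves $(2)$. Assertion $(3)$ follows from Theorem \ref{A} with $e=1$, and from \S\ref{frob}.
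\end{proof}

\begin{example}
The same argument applies to polynomial rings on any set of variables. So the ring of symmetric functions, and the representation ring of a simply connected compact Lie group, have lifts for which the Frobenius at $p$ is the Adams operation $\psi^p$.
\end{example}

\begin{example}
For every $g$ in the $p$-completion of $\Z[t]$, there is a flat $E_\infty$-ring with the homotopy ring of $S[t]$ in which $\delta(t) = g$. For odd $p$, the equivalence classes of flat affine lines over $S$ correspond bijectively to the conjugacy classes of Frobenius lifts $t \mapsto t^p + pg$.
\end{example}

Because Theorem \ref{A} controls mapping spaces in a range, lifts can be glued.

\begin{corollary}
Let $p$ be odd, and let $X$ be a smooth $p$-adic formal scheme over $\Z_p$ whose special fiber is quasi-projective of dimension $\leq 2p-4$. The following conditions are equivalent:
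\begin{itemize}
\item[$(1)$] There is a sheaf of $E_\infty$-rings on $X$ whose values on affine open sets are flat, with $\pi_0$ given by $\mathcal{O}_X$.
\item[$(2)$] The formal scheme $X$ admits a lift of Frobenius.
\end{itemize}
\end{corollary}

\begin{proof}
The implication $(1) \Rightarrow (2)$ follows from the naturality of $\delta$. For the converse, cover $X$ by $2p-3$ affine open sets. Their intersections give a diagram of $\delta$-rings indexed by a partially ordered set of dimension $2p-4$. By Theorem \ref{A} and Lemma \ref{diagram} (with $n = 2p-5$), it lifts to a diagram of flat $E_\infty$-rings. Each of these determines a sheaf on the corresponding affine open set, by localization. The maps in the diagram identify the restrictions of these sheaves, as one checks modulo $p$. So the sheaves glue.
\end{proof}

\begin{warning}\label{warn}
The mapping spaces in Theorem \ref{A} need not be discrete, even when $e=0$. Let $p$ be odd and $R = S[t]$. Let $R'$ be the lift of the $\delta$-ring of symmetric polynomials in $\pi_0 R^{\otimes p} = \Z_p[t_1, \ldots, t_p]^\wedge_p$, and let $f: R' \rightarrow R^{\otimes p}$ realize the inclusion. Suppose that $\Map(R', R^{\otimes p})$ and $\Map(R',R)$ are both discrete. Then $f$ factors through $(R^{\otimes p})^{hC_p}$, and the composite $R' \rightarrow R^{hC_p}$ with the multiplication map factors through the constant map $R \rightarrow R^{hC_p}$.

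The Tate diagonal $R \rightarrow (R^{\otimes p})^{tC_p}$ is an equivalence \cite[Theorem III.1.7]{NS}. Under it, the multiplication map induces the Frobenius $\varphi: \pi_0 R \rightarrow \pi_0 R^{tC_p} \simeq \pi_0 R$. It would follow that every symmetric polynomial, restricted to the diagonal, lies in the image of $\varphi$. But $t_1 + \cdots + t_p$ restricts to $pt$, which is not a power series in $t^p$.
\end{warning}

\end{document}
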